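\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\OO}{\mc{O}}
\newcommand{\Oh}{\widehat{\OO}}
\newcommand{\X}{\mc{X}}
\newcommand{\Z}{\mc{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\vf}{\mathrm{vf}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Spec}{Spec}

\title[Zero-cycles and weak approximation]{From zero-cycles to weak approximation over function fields of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

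\begin{document}

\begin{abstract}
Let $X$ be a smooth, projective, separably rationally connected variety over the function field of a curve over a field $k$. We prove that local points which are rationally equivalent to one global zero-cycle are approximated, to any order, by a geometrically integral family of sections. When $k$ is pseudo-algebraically closed, this determines the closure of the set of rational points, at all places and in all characteristics.
\end{abstract}

\maketitle

\section{Statement of results}

Fix a field $k$ of any characteristic and a smooth, projective, geometrically connected $k$-curve $B$ with function field $K$.

\begin{notat}
For a closed point $v$ of $B$, write $\Oh_v$ for the completed local ring and $K_v$ for its fraction field. Throughout, $S$ is a finite nonempty set of closed points and $B^0=B-S$.
\end{notat}

A field $k$ is \emph{pseudo-algebraically closed} (PAC) if every geometrically integral $k$-variety has a $k$-point. Separably closed fields, pseudo-finite fields and infinite algebraic extensions of finite fields are PAC, as is every algebraic extension of a PAC field \cite{FJ}. A field $k$ is \emph{large} if it is existentially closed in $k((\ep))$. PAC fields, real closed fields and local fields are large \cite{Pop}.

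For a smooth variety $X$ of positive dimension, $X^{\vf}$ denotes the open set swept out, over an algebraic closure, by very free rational curves. A smooth, projective, geometrically connected $X$ is \emph{separably rationally connected} (SRC) if $X^{\vf}\neq\emptyset$, and then $X^{\vf}=X$ \cite[IV.3.9]{Kol96}. \emph{$R$-equivalence} is the equivalence relation generated by $\phi(0)\sim\phi(1)$ for rational maps $\phi:\PP^1\dashrightarrow X$ defined at $0$ and $1$.

\begin{defn}
Let $X$ be an SRC variety over $K$. An \emph{$S$-model} of $X$ is a smooth, quasi-projective morphism $\X\to B$ with generic fiber $X$ and geometrically irreducible fibers, which over $B^0$ is projective with SRC fibers. We say that $S$ \emph{contains the bad places} if $X$ has a smooth, projective model over $B^0$ with SRC fibers.
\end{defn}

\begin{rmk}\label{rmk-jets}
Such models encode approximation problems. Suppose $S$ contains the bad places, and let $x_v\in X(K_v)$ for $v\in S$. Extend the model over $B^0$ to a projective model, and repeatedly blow up the point to which $x_v$ specializes. Eventually $x_v$ passes through the smooth locus \cite[Chapter 3]{BLR}. Blow up further, and keep in the fiber over $v$ only the smooth part of the last exceptional divisor, which is an affine space. This gives $S$-models for which the sets $\X(\Oh_v)$ form a basis of neighborhoods of $x_v$.
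\end{rmk}

\begin{thm}\label{thm-main}
Let $\X$ be an $S$-model of an SRC variety $X$, and let $x_v\in\X(\Oh_v)$ for $v\in S$. Assume there is a zero-cycle on $X$ which, for every $v\in S$, is rationally equivalent to $x_v$ on $X_{K_v}$. Then the $k$-scheme of sections of $\X\to B$ has a smooth, geometrically integral, open subscheme.
\end{thm}

The local-global principle of Roth and Starr \cite[Theorem 1.6]{RS} assumes an algebraically closed ground field, a section, and a local deformation of a curve containing that section. Theorem \ref{thm-main} assumes none of these. Over a PAC field its hypothesis is also necessary.

\begin{cor}\label{cor-PAC}
Let $k$ be PAC, let $X$ be SRC, and let $S$ contain the bad places. A point $(x_v)$ of $\prod_{v\in S}X(K_v)$ lies in the closure of $X(K)$ if and only if some zero-cycle on $X$ is rationally equivalent to $x_v$ over $K_v$ for every $v\in S$.
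\end{cor}

\begin{cor}\label{cor-N}
Let $k$ be PAC and let $X$ be SRC. Let $N$ be the product of the degree of a closed point of $X$ and a positive integer that kills the group $A_0(X_L)$ of degree zero cycle classes for every extension $L/K$. If every finite separable extension of $k$ has degree prime to $N$, then $X(K)$ is dense in $\prod_v X(K_v)$, the product over all places.
\end{cor}

Such an integer $N$ always exists \cite[Proposition 11]{CT05}. For algebraically closed $k$ the product is nonempty \cite{GHS,dJS}, and Corollary \ref{cor-N} is the conjecture of Hassett and Tschinkel \cite{HT06}, in every characteristic.

\begin{cor}\label{cor-finite}
With hypotheses as in Theorem \ref{thm-main}, let $k=\FF_q$. Then $\X\to B$ has a section defined over $\FF_{q^r}$ for every sufficiently large $r$.
\end{cor}

The proofs use the following extension of the Roth--Starr principle to large fields. Here $X$ need not be proper.

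\begin{defn}
Let $\X\to B$ be separated and of finite type, with generic fiber $X$. Let $t$ be a uniformizer at $v$ and put $A=\Oh_v[[\ep]]$. A point $x\in X(K_v)$ \emph{deforms into $\X$} if some $\sigma\in X(A_{(\ep)})$ reduces to $x$ modulo $\ep$ and, as a point over the fraction field of $A$, extends to a point of $\X(A_{(t)})$.
\end{defn}

\begin{thm}\label{thm-large}
Let $k$ be large and let $X$ be smooth and quasi-projective over $K$. Let $(x_v)$ lie in the closure of $X^{\vf}(K)$ in $\prod_{v\in S}X(K_v)$. If every $x_v$ deforms into $\X$, then some point of $X^{\vf}(K)$ lies in $\X(\Oh_v)$ for every $v\in S$. Consequently this closure is a union of products of $R$-equivalence classes.
\end{thm}

A formal family as in \cite[Definition 1.4]{RS} is a deformation into the affine blowing up along the given jet. Thus Theorem \ref{thm-large} contains the existence of the section in \cite[Theorem 1.6]{RS}. Its last sentence extends Hassett's criterion \cite[Proposition 1.9]{RS}.

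\begin{rmk}
Over $\mathbb{C}$, approximation at places of good reduction is the theorem of \cite{HT06}. A proof at all places has been claimed by Liu \cite{Liu}. Wu \cite{Wu}, building on the analytic method of Du, Guo and Xie \cite{DGX}, proves the stronger tight approximation over $\mathbb{R}$ and $\mathbb{C}$. Work of Starr and Tian on the SRC case is announced in \cite[Remark 2.3]{CaoT}. We claim no priority for algebraically closed ground fields. Over PAC and finite ground fields, the closest results known to us are those of Koll\'ar and Szab\'o \cite{KS} for constant families and of Hu \cite{Hu}. Hu assumes a rational point and treats places of good reduction.

Several ideas below are borrowed. Degenerating a multisection to a union of sections is the method of Graber, Harris and Starr \cite{GHS}. Gluing curves to make evaluation fibers irreducible is due to Koll\'ar and Szab\'o \cite{Kol03,KS}. Curves are studied up to attaching further curves in \cite{dJHS,KT}. Passing to effective zero-cycles of large degree is standard, cf.\ \cite{Wit}.
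\end{rmk}

\begin{rmk}
For $k=\FF_q$ one would like to take $r=1$ in Corollary \ref{cor-finite}. We do not prove this, and our threshold for $r$ depends on the order of approximation. For finite $k$, the existence of the zero-cycle is conjecturally governed by the Brauer--Manin obstruction. Tian and Xu \cite[Theorem 1.4]{TX} prove a cohomological form of that conjecture away from the characteristic, given a regular projective model. We do not use their result.
\end{rmk}

\section{Attaching teeth}

Let $f:C\to Z$ be a morphism from a connected, projective, nodal curve to a smooth variety. Let $P$ be a finite set of marked smooth points of $C$. The cokernel of
\begin{equation}\label{eq-obs}
\mathrm{Ext}^1(\Omega_C,\OO_C(-P))\longrightarrow H^1(C,f^*T_Z(-P))
\end{equation}
is an obstruction space for deforming $(C,P,f)$ with the values at $P$ prescribed. Call $(f,P)$ \emph{unobstructed} if \eqref{eq-obs} is surjective and each node is smoothed by some element of its kernel. This is an open condition. It implies that the stack of pointed maps is smooth at $f$, also over $Z^P$ and over the base of any deformation of $Z$. It also implies that a general deformation with the same values at $P$ has smooth domain.

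Let $\Z\to B$ be smooth. A \emph{tooth} is a very free morphism from $\PP^1$ to a fiber over $B^0$, to be attached at $0\in\PP^1$. A \emph{broken section} is a $B$-morphism to $\Z$ from a curve obtained from $B$, the \emph{handle}, by attaching trees of $\PP^1$'s at points of $B^0$. Small deformations of a broken section are broken sections. For a section $s$ write $N_s=s^*T_{\Z/B}$. Then $(s,P)$ is unobstructed exactly when $H^1(B,N_s(-P))=0$. This implies $H^1(B,N_s(-D))=0$ for all divisors $D$ with $\deg D\leq \deg P-g(B)$.

The next two lemmas are standard, cf.\ \cite[\S2]{GHS}, \cite{HT06}, \cite{Kol04}.

\begin{lem}\label{lem-teeth}
Let $k$ be algebraically closed. Let $f$ be a broken section with $P$ on the handle, or a morphism from $\PP^1$ to a fiber $Z$ over $B^0$. Let $\mc{T}$ be an open subscheme of the scheme of teeth, with members through the image of a general point of each component. Then attaching finitely many teeth from $\mc{T}$ makes $(f,P)$ unobstructed, and attaching further teeth preserves this. The teeth may be chosen in any dense set of pairs of a point and a tooth through its image.
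\end{lem}

\begin{proof}
Attach a tooth with tangent vector $\xi$ at a point with local parameter $x$. The target of \eqref{eq-obs} does not change. Smoothing the new node adds the class of the principal part $\xi/x$ to the image. It suffices to show that these classes, together with the image of the locally trivial deformations, span the target. We then attach enough teeth that this remains true when any one is omitted.

Let $\theta\in H^0(C,f^*\Omega_Z\otimes\omega_C(P))$ annihilate all these classes. Since teeth are very free, the vectors $\xi$ at a given point fill an open subset of the vertical tangent space. So $\theta$ kills all vertical vectors, which settles the case of a map to a fiber. On a handle, $\theta$ also kills the tangent vector of the handle, hence vanishes. On each tree it is then a regular section of the dualizing sheaf of the tree, hence zero.
\end{proof}

\begin{lem}\label{lem-lift}
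Let $k$ be infinite, let $D$ be a divisor on $B$, and let $\Z\to B_{k[[\ep]]}$ be smooth and separated. Suppose that modulo $\ep$ there is a section $s$ whose generic point lies on a very free curve in its fiber. Then over $k((\ep))$ there is a section $s'$ with the same property and with $H^1(N_{s'}(-D))=0$.
\end{lem}

\begin{proof}
The scheme $\mc{T}$ of teeth through points of $s(B)$ is smooth over $B$. Take a curve $\Gamma\subset\mc{T}$ which is \'etale over $B$. A general very ample divisor on its smooth compactification is \'etale over $k$, lies in $\Gamma$, and embeds in $B$. Such divisors are dense in $\mc{T}$. By Lemma \ref{lem-teeth}, with $P$ \'etale of large degree, we can therefore attach teeth to $s$ to get an unobstructed broken section defined over $k$. The stack of broken sections is smooth over $k[[\ep]]$ at this point. A general $k[[\ep]]$-point through it has the required generic fiber.
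\end{proof}

\section{Dilatations along moving divisors}

Here we replace the pseudo-ideal sheaves of \cite{RS} by a variant of N\'eron's smoothening. Let $X$ be a smooth $K$-variety, with a smooth, separated model $\mc{Y}$ over $B^0$. Let $R$ be a complete, Noetherian, local $k$-algebra with residue field $k$.

For $v\in S$, let $A_0$ be the local ring of $B_R$ at $v$, let $A=A_v$ be its completion, and put $\mf{q}=\mf{m}_RA$. A \emph{germ at $v$} is a point $\sigma\in X(A_{\mf{q}})$. Let $t$ be a uniformizer at $v$, and let $g\in tA$ with $g\notin\mf{q}$. Then $A/gA$ is finite and flat over $R$, and it is a quotient of $A_0$ by Nakayama's lemma. So $g$ defines a relative Cartier divisor on $B_R$. After multiplying by a unit we have $g\in A_0$, and $A_0/g^m=A/g^m$ for all $m$.

\begin{lem}\label{lem-dil}
Let germs $\sigma=\sigma_v$ be given for $v\in S$. Let the elements $g=g_v$ be sufficiently divisible, and let $D$ be the sum of their divisors. For $m\gg0$ there are smooth, separated $B_R$-schemes $\Z_m$, equal to $\mc{Y}_R$ away from $D$, with the following properties at each $v$.
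\begin{enumerate}
\item[(i)] The germ $\sigma$ extends to an $A$-point of $\Z_m$.
\item[(ii)] Let $\mc{U}$ be a separated $A$-scheme of finite type, equal to $X$ over $A[1/g]$. Let $\Lambda$ be a Noetherian $A$-scheme on which $g$ is not a zero divisor, and suppose that $\sigma$ extends to $\bar\sigma:\Lambda\to\mc{U}$. Then for $m\gg0$ the identity of $X$ extends to a morphism $\Z_m\times_{B_R}\Lambda\to\mc{U}$. Where $g=0$, this morphism factors through $\bar\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
The reduction of $\sigma$ modulo $\mf{q}$ has a neighborhood in $X$ of the form
$$V=\{F(y,u)=0,\ H(y,u)\neq0\}\subset\AAA^n\times\AAA^1,$$
with $F_u$ invertible on $V$. Choose $g$ so that $\sigma=(\alpha,\beta)$ lies in $V(A[1/g])$. Choose $(\alpha_m,\beta_m)$ with entries in $A_0[1/g]$, congruent to $(\alpha,\beta)$ modulo $g^{3m}A$. Substitute
$$y=\alpha_m+g^{2m}y',\qquad u=\beta_m+g^mu'.$$
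Put $\delta=F_u(\alpha_m,\beta_m)$. For some $a$ independent of $m$, we have $\delta^{-1}\in g^{-a}A_0$, and Taylor's formula gives $F-g^m\delta u'\in g^{2m-a}A_0[y',u']$. Arguing in the same way for $H$, we get for large $m$
$$F=g^m\delta\,(u'+gF'),\qquad H=H(\alpha_m,\beta_m)(1+gH'),$$
with $F',H'\in A_0[y',u']$. The $A_0$-scheme $\{u'+gF'=0,\ 1+gH'\neq0\}$ equals $V$ over $A_0[1/g]$. It is smooth, by the Jacobian criterion along $g=0$, and $\sigma$ is an $A$-point of it. Spread it out over a neighborhood of the divisor of $g$, and glue it to $\mc{Y}_R|_{B_R-D}$ along $V$. Doing this for every $v$ gives $\Z_m$.

Assertion (ii) is local on $\Lambda$. So assume that $\Lambda$ is affine and that $\bar\sigma$ lands in an affine open $U\subset\mc{U}$ with coordinates $\phi_j$. Over $\Lambda[1/g]$, choose a function $Q$ on $V$ which vanishes off $U$ and has $Q(\sigma)=1$. After replacing $Q$ by a power, $\phi_j=P_j/Q$ with $P_j$ regular on $V$. On the chart just constructed, $y-\alpha$ and $u-\beta$ are divisible by $g^m$. Hence for $m\gg0$ the functions $Q-1$ and $P_j-\phi_j(\bar\sigma)$ are regular and divisible by $g$. So the $P_j/Q$ define the required morphism near $g=0$.
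\end{proof}

Suppose $\mc{U}$ comes from a $B_R$-scheme equal to $\mc{Y}_R$ away from $D$, and $\Lambda$ is the part of $\Spec A$ over an open subset of $\Spec R$. Then the morphisms in (ii) descend, by faithful flatness, to a morphism of $B_R$-schemes over that open subset.

\section{Stable classes of sections}\label{sec-stable}

We need one result of Koll\'ar and Szab\'o. It follows from \cite[Theorem 16]{KS}, applied to $Y\times\PP^2$.

\begin{thm}[Koll\'ar--Szab\'o]\label{thm-KS}
Let $Y$ be an SRC variety over a perfect field $L$, and let $x,y\in Y(L)$. There is a family of very free morphisms $\PP^1\to Y$ with $0\mapsto x$ and $\infty\mapsto y$, parameterized by a geometrically irreducible $L$-variety.
\end{thm}

We also use the following observation. For a smooth morphism $Y\to T$ of irreducible varieties or stacks, the components of the geometric generic fiber are disjoint and conjugate. So this fiber is irreducible as soon as the generic fiber receives a morphism from a geometrically irreducible variety over the perfect closure of the function field of $T$.

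In the rest of this section and in the next, $k$ is algebraically closed and $\X$ is an $S$-model of $X$. A section $s$ is \emph{free} if $N_s$ is globally generated and $H^1(B,N_s)=0$. The scheme of free sections is smooth, and we call its irreducible components \emph{families}. For a family $M$, the evaluation map $M\times B\to\X$ is smooth.

Let $\mc{W}$ be the scheme of teeth. Evaluation at $(0,\infty)$ is a smooth morphism $\mc{W}\to\X\times_B\X$.

\begin{defn}
An irreducible component $W$ of $\mc{W}$ is \emph{admissible} if, for each component $V$ of $W_{\Kb}$, evaluation at $0$ gives a map $V\to X_{\Kb}$ with geometrically irreducible generic fiber. Denote by $\mc{W}^*$ the union of the components for which the same holds for $V\to (X\times X)_{\Kb}$.
\end{defn}

Components of $\mc{W}^*$ are admissible. By Theorem \ref{thm-KS} at the generic point of $(X\times X)_{\Kb}$, and the observation above, $\mc{W}^*$ is nonempty. Enlarge $S$ so that $\mc{W}^*\to B^0$ is surjective. This changes neither the families nor the set of admissible components.

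\begin{lem}\label{lem-irr}
Let $N$ be a component of $\mc{W}_{\Kb}$, evaluated at $0$, or let $N=M_{\Kb}$ for a family $M$, evaluated at the generic point of $B$. Let $V$ be a component of $\mc{W}^*_{\Kb}$. The smoothings of the curves parameterized by $N\times_XV$ lie in a single component $N'$ of the same kind, and $N'\to X_{\Kb}$ has geometrically irreducible generic fiber.
\end{lem}

\begin{proof}
Mark each glued curve at the point $\infty$ of the tooth from $V$. For a geometric generic point $y$ of $X$, the curves with marked value $y$ form $N\times_XV_y$. This is irreducible, because both factors are smooth over $X$ and $V_y\to X$ has geometrically irreducible generic fiber. The vertical tangent bundle, twisted down by the marked point, has no $H^1$ on the glued curves. So the curves can be smoothed, and on the stack of such marked curves evaluation is smooth at these points. Now apply the observation.
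\end{proof}

\begin{lem}\label{lem-adm}
Let $b\in B^0$. Admissible teeth pass through every point of $\X_b$. Every morphism $\rho:\PP^1\to\X_b$, with a finite marked set $P$, can be turned into an admissible tooth by finitely many steps of two kinds: attaching an admissible tooth away from $P$, and deforming with the values at $P$ fixed.
\end{lem}

\begin{proof}
Suppose first that $\rho$ is very free and that $(\rho,P+q)$ is unobstructed for a further point $q$. Deform so that $\rho(q)$ is general, attach there a tooth from $\mc{W}^*$, and smooth. The glued curve deforms into the geometric generic fiber, so its smoothing is admissible by Lemma \ref{lem-irr}. Taking $P=\{0\}$ gives admissible teeth through every point. In general, add three marked points and apply Lemma \ref{lem-teeth} with admissible teeth. After smoothing we are in the first case.
\end{proof}

Let $M$ be a family and let $W$ be admissible. The combs with handle in $M$ and one tooth in $W$ form the scheme $(M\times B^0)\times_{\X}W$. It is smooth over $B$. Its geometric generic fiber is the union of the irreducible varieties $M_{\Kb}\times_XV$, and these are conjugate. So it is irreducible. The combs are unobstructed and smooth to free sections, which therefore lie in a single family $M+W$. Smoothing a comb with two teeth shows that $(M+W)+W'=(M+W')+W$.

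\begin{defn}
Let $G^+\subset G$ be the free commutative monoid and the free abelian group on the admissible components. The $G$-set $\Pi$ of \emph{stable classes} consists of the formal differences $M-g$, with $M$ a family and $g\in G^+$. Here $M-g=M'-g'$ if $M+g'+g''=M'+g+g''$ for some $g''\in G^+$.

Consider a smooth model which agrees with $\X$ over $B^0$. A $\Pi$-valued function on its broken sections is \emph{additive} if it is locally constant and increases by $W$ whenever a tooth from an admissible component $W$ is attached.
\end{defn}

Let $f$ be a broken section of $\X$. Mark $g(B)+1$ points on its handle, and attach admissible teeth, of total class $g\in G^+$, to make it unobstructed. The smoothings lie in a single family $M$. Define $[f]=M-g$.

If one more admissible tooth is attached, it deforms along with the smoothing, so $M$ is replaced by $M+W$. Any two sets of teeth can be compared with a third set disjoint from both. Hence $[f]$ is well defined. Since teeth deform along with $f$, the function $[f]$ is additive. It is unchanged by extension of the algebraically closed ground field.

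\begin{rmk}\label{rmk-add}
By Lemma \ref{lem-adm}, for each $\rho:\PP^1\to\X_b$ with $b\in B^0$, and each finite $P\subset\PP^1$, there is an element $g\in G$ with the following property. Attaching $\rho$ by any point of $P$ increases every additive function by $g$.
\end{rmk}

\begin{lem}\label{lem-desc}
Suppose $\X\to B$ is defined over a subfield $k_0$ with algebraic closure $k$. If $\mathrm{Aut}(k/k_0)$ fixes an element of $\Pi$, then it fixes a family.
\end{lem}

\begin{proof}
Families and elements of $G^+$ have finite orbits. Write the fixed element as $M-g$, enlarging $g$ so that it is invariant. Then all conjugates $M'$ of $M$ have the same stable class. So $M'+g'=M+g'$ for all $M'$ and some $g'\in G^+$, which we again enlarge to be invariant. The family $M+g'$ is fixed.
\end{proof}

\section{Degenerating multisections}

\begin{lem}\label{lem-lambda}
Let $R$ be a normal, complete, Noetherian, local $k$-algebra with residue field $k$. Let $\Z\to B_R$ be smooth and separated, and equal to $\X_R$ away from a relative divisor whose closed fiber is supported in $S$. Assume that this identification extends to a morphism $\Z\to\X$ over a nonempty open $U\subset\Spec R$. There is a unique additive function $\lambda_{\Z}$ on broken sections of the closed fiber such that every lift of $f$ to $R$ has class $\lambda_{\Z}(f)$ at all points of $U$.
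\end{lem}

\begin{proof}
Attach admissible teeth, of class $g$, to make $f$ unobstructed. The stack of broken sections of $\Z$ is then smooth over $R$ at this point, so it is normal there. Over $U$, the unique component through the point is connected and maps to the stack of broken sections of $\X$. It therefore has a constant class $a$. Put $\lambda_{\Z}(f)=a-g$. Teeth extend along any deformation of $f$. This gives independence of the teeth, additivity, and the assertion on lifts. Uniqueness holds because the unobstructed broken section lifts to $R$.
\end{proof}

Let $\Pi^{[e]}$ be the quotient of $\Pi^e$ by the group $\{(g_i)\in G^e:\sum g_i=0\}$.

\begin{prop}\label{prop-sp}
Let $\mc{C}$ be a flat, projective $k[[\gamma]]$-curve with smooth generic fiber, and with a finite morphism to $B_{k[[\gamma]]}$. Assume that its closed fiber is a connected nodal union of copies $B_1,\dots,B_e$ of $B$, with all nodes over $B^0$. Let $F$ be an algebraic closure of $k((\gamma))$. To every $B$-morphism $f:\mc{C}_F\to\X$ one can attach an element $c(f)\in\Pi^{[e]}$, compatibly with isomorphisms of all the data, such that
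\begin{enumerate}
\item[(i)] if $f$ extends to $\mc{C}\to\X$, then $c(f)=([f|_{B_1}],\dots,[f|_{B_e}])$, and
\item[(ii)] $c$ is constant on every irreducible $F$-variety of such morphisms.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline{\X}$ be a projective model containing $\X$ as a dense open subset. The stack of stable maps to $\mc{C}\times_B\overline{\X}$ of fixed genus and degree is proper \cite{AO}. So $f$ extends to a stable map over a finite extension $O=k[[\ep]]$ of $k[[\gamma]]$. Its closed fiber is obtained from $\bigcup B_i$ by inserting trees of rational curves. Discard the trees over $S$. Over each node of $\bigcup B_i$, cut the curve at a node separating the two branches. This leaves $e$ broken sections $f_1,\dots,f_e$ over $B^0$.

The map $\mc{C}\to B_{k[[\gamma]]}$ is \'etale at the point of $B_i$ over $v\in S$. So $f$ defines there a germ $\sigma_{i,v}$, which extends to $\Spec A_v[1/\ep]\to\X$. Call $\Z_i\to B_O$ \emph{adapted} if it is as in Lemma \ref{lem-lambda} and all the $\sigma_{i,v}$ extend to $A_v$-points of it. By Lemma \ref{lem-dil}, adapted models exist, and any two receive morphisms from a third. The curve $f_i$ extends to a broken section of the closed fiber of $\Z_i$. Define
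$$c(f)=(\lambda_{\Z_1}(f_1),\dots,\lambda_{\Z_e}(f_e))\in\Pi^{[e]}.$$

Lifts map to lifts under a morphism of adapted models and under an extension of $O$. So $c(f)$ depends neither on the $\Z_i$ nor on $O$. Removing the rational components one at a time and using Remark \ref{rmk-add} shows that it does not depend on the cuts. For (i), take $\Z_i=\X_O$. The same definition applies over any complete discrete valuation ring extending $k[[\gamma]]$ with algebraically closed residue field.

It suffices to prove (ii) for an irreducible curve $T$ of morphisms. By properness and Chow's lemma, after enlarging $O$ there is a normal, projective, flat $O$-curve $\Sigma$ with geometrically connected fibers, carrying a family $\widetilde{\mc{C}}$ of stable maps, with the following property. A dense open subset $\Sigma^0$ of the generic fiber surjects onto $T$, and over $\Sigma^0$ the family is pulled back from $T$. Each generic point $\xi$ of the closed fiber of $\Sigma$ gives a discrete valuation ring, and hence an element $c(\xi)$.

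\begin{claim}\label{claim-sp}
If $f\in\Sigma^0(F)$ specializes to a closed point $\tau$ in the closure of $\xi$, then $c(f)=c(\xi)$.
\end{claim}

Every closed point of the closed fiber is such a specialization, and the closed fiber is connected. So the claim implies (ii).

To prove the claim, let $R$ be the completed local ring of $\Sigma$ at $\tau$, which is normal. Let $\mf{p}\subset R$ be a prime over $\xi$, and let $U\subset\Spec R$ be the preimage of $\Sigma^0$. Fix $i$. The family defines germs $\sigma_{i,v}$ over $R$. Choose the $g_v$ in Lemma \ref{lem-dil} so that $\widetilde{\mc{C}}\to\mc{C}_R$ is an isomorphism over $A_v[1/g_v]$. Take $\Z_i=\Z_m$, with $m$ so large that Lemma \ref{lem-dil}(ii) holds for both pairs
$$(\Lambda,\mc{U})=(\Spec A_v\times_RU,\ \X)\qquad\text{and}\qquad(\Lambda,\mc{U})=(\Spec A_v\times_{\mc{C}_R}\widetilde{\mc{C}},\ \overline{\X}).$$

Choose cuts over the geometric generic point of $\Spec R/\mf{p}$. The nodal locus is finite and unramified over the strictly Henselian ring $R$, so these nodes extend to sections over $R/\mf{p}$. Cut along them. In the $i$th piece, replace the part over the divisor $D$ by the sections $\sigma_{i,v}$ of $\Z_i$. This is a family of broken sections of $\Z_i$ over $R/\mf{p}$. Attach to it admissible teeth, of class $h_i$, making its closed fiber unobstructed. By smoothness the result extends to a family $f_i'$ over $R$. Let $a_i+h_i$ be the class of $f'_i$ over $U$.

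Pull back along the arc defined by $f$. Then $\Z_i$ becomes an adapted model, and $f_i'$ becomes a lift of $f_i$ with its teeth. Hence $c(f)=(a_1,\dots,a_e)$.

Next pull back to a complete discrete valuation ring $O'$ dominating $R_{\mf{p}}$, with algebraically closed residue field. Write $D_{O'}=D'\sqcup D''$, where the closed fiber of $D'$ is supported in $S$ and that of $D''$ in $B^0$. Let $\Z_i'$ equal $\Z_i$ away from $D''$ and $\X$ away from $D'$. This model is adapted. Along $D''$, modify the domain of $f_i'$ by the modification $\widetilde{\mc{C}}\to\mc{C}_R$, which is trivial on the generic fiber. By our second choice of $(\Lambda,\mc{U})$, the map $f_i'$ extends to the modified curve as a morphism to $\X$, and over $D''$ it agrees with the given stable map. We obtain a family of broken sections of $\Z'_i$ with the same generic fiber as $f_i'$. Its closed fiber is the $i$th piece at $\xi$ together with the teeth. Hence $c(\xi)=(a_1,\dots,a_e)$ as well.
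\end{proof}

\subsection{Uniqueness of sections up to teeth}

\begin{prop}\label{prop-trans}
Any two elements of $\Pi$ lie in the same $G$-orbit.
\end{prop}

\begin{proof}
We first reduce to $B=\PP^1$. Choose a finite, separable morphism $\pi:B\to\PP^1$, and let $\X'$ be the Weil restriction of $\X$. Its fibers are iterated affine space bundles over products of fibers of $\X$, so it is an $S'$-model for some $S'$. Take $S'$ to contain $\pi(S)$ and the branch points. The two models have the same sections. By Lemma \ref{lem-teeth}, each $G$-orbit in $\Pi$ contains the class of a section which is free for $\X'$. Attaching a tooth in $\X'$ and smoothing amounts to attaching several rational curves in fibers of $\X$ and smoothing. This preserves the $G$-orbit, by Remark \ref{rmk-add}. So it suffices to treat $\X'$.

Assume now $B=\PP^1$, and let $M_1,M_2$ be families. By Lemma \ref{lem-irr}, after adding to $M_1$ a component of $\mc{W}^*$, the map $(M_1)_{\Kb}\to X_{\Kb}$ has geometrically irreducible generic fiber. Put
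$$Q_0=(M_1\times B)\times_{\X}(M_2\times B).$$
Then $Q_0\to B$ is smooth with geometrically irreducible generic fiber. It is surjective, because the fibers of $\X$ are irreducible.

Regard $B$ as the pencil of lines through a point $o\in\PP^2$. The total transforms of conics in the blowing up at $o$ form a flat family of curves $C_h\to B$, for $h\in\PP^5$. Let $\mc{M}$ be the scheme of pairs $(h,f)$, where $f:C_h\to\X$ is a $B$-morphism with $H^1(C_h,f^*T_{\X/B})=0$. It is smooth over $\PP^5$.

Let $\mc{L}$ be the variety of ordered pairs $(\ell_1,\ell_2)$ of distinct lines with $o\notin\ell_2$. It maps to $B$ by projecting the point $\ell_1\cap\ell_2$. The variety $Q=\mc{L}\times_BQ_0$ is irreducible. A point of $Q$ gives free sections $s_1,s_2$ which agree at the image of $\ell_1\cap\ell_2$. Using $s_i$ on the total transform of $\ell_i$ gives a point of $\mc{M}$. Let $\mc{M}'$ be the component of $\mc{M}$ containing the image of $Q$.

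\begin{claim}
The generic fiber of $\mc{M}'\to\PP^5$ is geometrically irreducible.
\end{claim}

Let $\nu:Y\to\PP^5$ be the normalization of $\PP^5$ in the algebraic closure of $k(\PP^5)$ in $k(\mc{M}')$. The smooth morphism $\mc{M}'\to\PP^5$ factors through $Y$, and has \'etale local sections through every point. Since $Y$ is normal, $\nu$ is \'etale along the image of $\mc{M}'$.

Fix $\ell_2$, and let $\ell_1$ run through a general pencil. This is a complete curve $\Lambda\subset\mc{L}$. It maps isomorphically to $B$, and also to a line in $\PP^5$. Thus $Q_\Lambda\to\Lambda$ is smooth and surjective, with geometrically irreducible generic fiber. Its image in $Y$ is therefore a section of $\nu$ over the whole line $\Lambda$, along which $\nu$ is \'etale. This section is open and closed in $\nu^{-1}(\Lambda)$. But the preimage of a line under a finite surjection from an irreducible variety to $\PP^5$ is connected \cite[Theorem 2.1]{FL}. So $\nu$ has degree one, proving the claim.

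Take a general point $(\ell_1,\ell_2,s_1,s_2)$ of $Q$. Then $(\ell_2,\ell_1,s_1,s_2)$ is also in $Q$, and both points lie over the same conic $h$. Take a general arc $\Spec k[[\gamma]]\to\PP^5$ through $h$. Both points lift along it to $\mc{M}'$, and by the claim the generic fibers of the two lifts lie in one irreducible variety. Proposition \ref{prop-sp} gives $([s_1],[s_2])=([s_2],[s_1])$ in $\Pi^{[2]}$. Thus $[s_1]$ and $[s_2]$ lie in one $G$-orbit.
\end{proof}

\section{Effective zero-cycles}

In this section $k$ is perfect and infinite, $X$ is SRC over $K$, and $L$ is $K$ or some $K_v$. In characteristic $p$ we have $[L:L^p]=p$. So every finite extension of a finite extension of $L$ is simple, and closed points of $X_L$ are geometrically curvilinear. Hence any finitely many closed points lie on a smooth, geometrically connected curve in $X_L$ \cite[Theorem 7]{AK}.

A \emph{cluster} is a finite, local complete intersection $L$-scheme with a morphism to $X$. Write $\approx$ for the equivalence relation generated by comparing the fibers at $0$ and $1$ of a finite, flat family of clusters over an open subset of $\AAA^1_L$. Sums of clusters are disjoint unions. An effective zero-cycle is regarded as a sum of reduced points.

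\begin{lem}\label{lem-cluster}
Let $x_v\in X(K_v)$ for $v\in S$. Let $z$ be a zero-cycle of degree $\delta>0$ on $X$ which is rationally equivalent to $\delta x_v$ for each $v$. Then there are two \'etale clusters over $K$, of degrees $e\geq2$ and $e+\delta$, which over each $K_v$ are $\approx$ to $ex_v$ and $(e+\delta)x_v$.
\end{lem}

\begin{proof}
We first record three facts over $L$.

(a) Let $P$ be a closed point of $X_L$ and let $\phi\in L(P)[y]$ be monic of degree $d$. The cluster $\Spec L(P)[y]/(\phi)\to P$ is $\approx dP$. To see this, interpolate linearly between $\phi$ and a polynomial with $d$ distinct rational roots.

(b) An effective divisor $E$ on a regular, projective curve mapping to $X_L$ gives a cluster $\langle E\rangle$. Let $\mc{N}$ be the monoid of $\approx$-classes generated by these clusters. Linearly equivalent divisors give the same class, using a pencil. If $H$ is base point free it can be moved off $E$, so $\langle E+H\rangle\approx\langle E\rangle+\langle H\rangle$. Given $E$ and $E'$, choose $H$ with both $H$ and $E+H$ base point free. Then
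$$\langle E+E'\rangle+\langle H\rangle\approx\langle E+H\rangle+\langle E'\rangle\approx\langle E\rangle+\langle E'\rangle+\langle H\rangle.$$
So $E\mapsto\langle E\rangle$ is additive in the group completion of $\mc{N}$. By (a), the class of $\langle E\rangle$ in that group is the class of the pushforward of $E$. Therefore rationally equivalent effective cycles $u,a$ satisfy $u+w\approx a+w$ for some $w\in\mc{N}$.

(c) If $Q$ is a closed point separable over $L$, then every $w\in\mc{N}$ is a summand of $mQ$ for large $m$. Indeed, $\langle E\rangle$ is a summand of $\langle E'\rangle$ whenever $E'-E$ is base point free. Taking $E'$ reduced of large degree and using (a), we may assume that $w$ is a closed point. On a smooth curve through $w$ and $Q$, the same remark shows that $w$ is a summand of the thickened point $\Spec L(Q)[y]/(y^m)$. Composing with $y\mapsto\lambda y$ and letting $\lambda$ tend to $0$ deforms its map to $X_L$ to a constant map. So this cluster is $\approx mQ$ by (a).

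Now put the support of $z$ on a smooth, geometrically connected curve. For large $d$, the divisors $dz$ and $(d+1)z$ are linearly equivalent to \'etale effective divisors $u$ and $u'$. Over $K_v$ put $a=d\delta x_v$ and $a'=(d+1)\delta x_v$. By (b) and (c), for large $m$, independent of $v$,
$$u+mu\approx a+mu,\qquad u+ma\approx a+ma,\qquad u'+ma\approx a'+ma.$$
Iterating the first two relations gives $2mu\approx ma+mu\approx2ma$. Hence $u+2mu\approx a+2ma$ and $u'+2mu\approx a'+2ma$. These are the required clusters.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm-large}]
Apply Lemma \ref{lem-dil} with $R=k[[\ep]]$ to the germs $\sigma_v$ deforming the $x_v$ into $\X$. Choose $\Z=\Z_m$ so that (ii) holds for $\Lambda=\Spec A_{(t)}$ and $\mc{U}=\X$. Let $\Z_0$ be its reduction modulo $\ep$. The set $\Z_0(\Oh_v)$ is an open neighborhood of $x_v$, and it does not depend on the model $\mc{Y}$ over $B^0$. Choose $s\in X^{\vf}(K)$ in all these neighborhoods. Then choose $\mc{Y}$ so that $s$ extends over $B^0$, which is possible by Lemma \ref{lem-dil} with $R=k$.

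By Lemma \ref{lem-lift}, $\Z$ has a section over $k((\ep))$ with generic point in $X^{\vf}$. This point extends to $\X$ over each $A_{(t)}$. Hence it extends over the local ring of $B_{k((\ep))}$ at each $v\in S$. These data spread out over a finitely generated $k$-subalgebra of $k((\ep))$. Since $k$ is large, that algebra has a $k$-point. Specializing gives the first assertion.

Now let $\phi:\PP^1_{K_v}\dashrightarrow X$ satisfy $\phi(0)=x_v$ and $\phi(1)=x'_v$. Let $\X$ be any model with $x'_v\in\X(\Oh_v)$. Put
$$\sigma=\phi\left(\frac{\ep}{\ep+t^n}\right).$$
The argument of $\phi$ is $0$ modulo $\ep$ in $A_{(\ep)}$, and it is $1$ modulo $t^n$ in $A_{(t)}$. So for large $n$, the germ $\sigma$ deforms $x_v$ into $\X$. The sets $\X(\Oh_v)$ form a basis of neighborhoods of $x'_v$. Thus $(x'_v)$ is in the closure, and the second assertion follows by induction along chains.
\end{proof}

Let $k$ be perfect, let $\X$ be an $S$-model, and form $\Pi$ and $G$ over $\overline{k}$. By Proposition \ref{prop-trans}, if $\Pi$ is nonempty then it is a torsor under a quotient $\overline{G}$ of $G$. The Galois group of $k$ acts on both with finite orbits, so there is a class $[\Pi]\in H^1(k,\overline{G})$. The torsor $\Pi^{[e]}$ has class $e[\Pi]$.

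\begin{prop}\label{prop-kill}
Let $k$ be perfect and PAC, and let $x_v\in\X(\Oh_v)$ for $v\in S$. Let $z$ be a zero-cycle of degree $\delta>0$ which is rationally equivalent to $\delta x_v$ for every $v\in S$. Then $\Pi$ is nonempty and $\delta[\Pi]=0$.
\end{prop}

\begin{proof}
Let $b\in B^0$. Then $X(K_b)\neq\emptyset$ by the PAC property and Hensel's lemma. Let $L/K_b$ be a finite extension. The reductions of any two $L$-points are joined by a very free curve over the residue field, by Theorem \ref{thm-KS}. This curve lifts through the two points. So $X(L)$ is a single $R$-equivalence class, and pushing forward shows that $A_0(X_{K_b})=0$. We may therefore enlarge $S$ as required in Section \ref{sec-stable}.

Let $u$ be either of the clusters of Lemma \ref{lem-cluster}, and let $e$ be its degree. It suffices to show that $\Pi^{[e]}$ has a Galois invariant element.

\begin{claim}\label{claim-1}
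There is a smooth, possibly disconnected cover $\widetilde{C}\to B$ of degree $e$, totally split over $S$, with a $B$-morphism $\widetilde{C}\to\X$.
\end{claim}

Let $H$ be the Hilbert scheme of local complete intersection subschemes of length $e$ in $X\times\PP^n$. It is smooth and quasi-projective. For large $n$, all the finitely many families occurring in the equivalences $u\approx ex_v$ embed in $X\times\AAA^n$ near $0$ and $1$. Two embeddings of one cluster are joined by linear interpolation. Thus $u$ defines a point of $H(K)$ which is $R$-equivalent, over $K_v$, to a set of $e$ distinct rational points lying above $x_v$.

The point $u$ lies in $H^{\vf}$. Indeed, the complement of the diagonals in $(X\times\PP^n)^e$ is \'etale over $H$, and very free curves through a given point of it can be moved off the diagonals \cite[II.3.7]{Kol96}. The totally split subschemes lying above $\X(\Oh_v)$ form an open subset of $H(K_v)$. By Theorem \ref{thm-large}, some point of $H(K)$ lies in all these open subsets. Let $\widetilde{C}$ be the normalization of $B$ in the corresponding \'etale $K$-algebra. This proves the claim.

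Choose a rational function $y$ on $\widetilde{C}$ which is regular above $S$ and takes distinct values in each fiber over $S$. Choose a very ample effective divisor $E$ on $B$, disjoint from $S$, whose pullback bounds the poles of $y$. Put $\mc{L}=\OO_B(E)$. The affine space $\mc{H}=\bigoplus_{i=1}^eH^0(B,\mc{L}^i)$ parameterizes curves
$$y^e+a_1y^{e-1}+\dots+a_e=0$$
in the total space of $\mc{L}$, each finite and flat over $B$. The characteristic polynomial of $y$ gives a reduced curve $C_1$ in this family. Its normalization is $\widetilde{C}$, and its singular points lie over $B^0$.

\begin{claim}\label{claim-2}
The relative scheme of $B$-morphisms from these curves to $\X$ has a geometrically irreducible open subscheme $\mc{M}$ dominating $\mc{H}$.
\end{claim}

For each $b$ below a singular point of $C_1$, choose $x_b\in\X(\Oh_b)$. Let $\mf{c}$ be the conductor divisor on $\widetilde{C}$. Dilating $\X\times_B\widetilde{C}$ gives a smooth model $\X'$ whose sections are the morphisms that agree on $\mf{c}$ with the pullbacks of the $x_b$. At the places of $\mf{c}$, $R$-equivalence is trivial. So Theorem \ref{thm-large}, applied to each component of $\widetilde{C}$ over its field of constants, gives a section of $\X'$. By Lemma \ref{lem-lift} and largeness, we may choose it so that its normal bundle twisted by $-\mf{c}$ has no $H^1$.

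The same vanishing then holds for the resulting $\tilde f:\widetilde{C}\to\X$, whose normal bundle contains that of the section with torsion quotient. By the congruences on $\mf{c}$, the map $\tilde f$ descends to $f:C_1\to\X$. The sheaf $f^*T_{\X/B}$ contains the direct image of $\tilde f^*T_{\X/B}(-\mf{c})$ with finite colength, so it has no $H^1$. Thus the relative scheme of morphisms is smooth over $\mc{H}$ at the $k$-point $f$. Take for $\mc{M}$ the component of the smooth locus through $f$. This proves the claim.

For general $b_1,\dots,b_e\in H^0(B,\mc{L})$, the curve $C_0$ with equation $\prod(y-b_i)=0$ is a connected nodal union of $e$ copies of $B$, with nodes over $B^0$. Our linear system embeds the total space of $\mc{L}$, so its generic member is smooth. Apply Proposition \ref{prop-sp} to a general arc through $C_0$ and a geometric point of $\mc{M}$ above it. This shows that $\Pi\neq\emptyset$. In particular $\X$ has a section $s$ over $\overline{k}$.

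Let $\Omega$ be an algebraic closure of $k(\mc{H})$, and let $C$ be the generic curve, considered over $\Omega$. Let $\Pi_C$ be the set of stable classes for the model $\X\times_BC\to C$. Put
$$\Gamma=\mathrm{Aut}(\Omega/k(\mc{H})),\qquad \Gamma_0=\mathrm{Aut}(\Omega/\overline{k}(\mc{H})).$$

\begin{claim}\label{claim-3}
The group $\Gamma_0$ acts trivially on $\Pi_C$.
\end{claim}

For every irreducible finite cover $B'\to B_{\overline{k}}$, the curve $B'\times_BC$ is irreducible. This is Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou} on the pullback of the total space of $\mc{L}$ to $B'$. It follows that each component of the scheme of teeth over $\overline{k}$ remains irreducible after pullback to $C$. So $\Gamma_0$ fixes every admissible component for $\X\times_BC$. It also fixes the class of the pullback of $s$. The claim now follows from Proposition \ref{prop-trans}, applied over $\Omega$.

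By Claim \ref{claim-2}, $\Gamma_0$ permutes the components of $\mc{M}_\Omega$ transitively. By Claim \ref{claim-3} they all have the same class in $\Pi_C$, and this class is therefore fixed by $\Gamma$. Lemma \ref{lem-desc} gives a geometrically irreducible variety $M$ over $k(\mc{H})$ parameterizing $B$-morphisms $C\to\X$. Spread $M$ out, with geometrically irreducible fibers, over a dense open subset of $\mc{H}$. Choose an arc $\Spec k[[\gamma]]\to\mc{H}$ through $C_0$ with generic point in this open subset.

Let $F$ be an algebraic closure of $\overline{k}((\gamma))$. By Proposition \ref{prop-sp}(ii), $c$ takes a single value on $M_F$. Each automorphism of $\overline{k}/k$ extends to an automorphism of $F$ over $k((\gamma))$, which preserves $M_F$ and each component of $C_0$. So this value is a Galois invariant element of $\Pi^{[e]}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
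The field $k$ has a regular extension which is PAC \cite[Chapter 13]{FJ}. Let $k'$ be the perfect closure of such an extension. The hypotheses persist over $k'$. The absolute Galois group of $k'$ surjects onto that of $k$, so the two groups fix the same families of free sections. By Proposition \ref{prop-kill} with $\delta=1$, the Galois group of $k'$ fixes an element of $\Pi$. By Lemma \ref{lem-desc} it fixes a family. This family descends to a smooth, geometrically integral, open subscheme of the $k$-scheme of sections.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-PAC}]
If the zero-cycle exists, apply Theorem \ref{thm-main} to the models of Remark \ref{rmk-jets}. Since $k$ is PAC, each of them has a section.

Conversely, $K_v$ is large, so there is a very free curve over $K_v$ through $x_v$ \cite[Theorem 1.4]{Kol99}. Deforming it with a second point fixed shows that the $R$-equivalence class of $x_v$ is open. Hence any point of $X(K)$ close enough to $(x_v)$ is a zero-cycle as required.
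\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-N}]
Let $(x_v)$ be a point of the product, and let $S$ contain the bad places. Write $N=dN_0$, where $d$ is the degree of a closed point $P$ and $N_0$ kills the groups $A_0(X_L)$. Then $N_0P$ is rationally equivalent to $Nx_v$ for all $v$.

Take a model as in Remark \ref{rmk-jets}. Proposition \ref{prop-kill}, over the perfect closure of $k$, gives $N[\Pi]=0$. The class $[\Pi]$ is also killed by the degree of some finite separable extension of $k$, which is prime to $N$. So $[\Pi]=0$. By Lemma \ref{lem-desc} and the PAC property, the model has a section.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-finite}]
Apply the Lang--Weil estimates to an affine open subset of the scheme given by Theorem \ref{thm-main}.
\end{proof}

\begin{thebibliography}{dJHS11}

\bibitem[AO01]{AO} D. Abramovich and F. Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001), 89--100.

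\bibitem[BLR90]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CaT26]{CaoT} Y. Cao and Z. Tian, \emph{Integral Hodge/Tate conjecture of quotients via weak approximation}, arXiv:2611.32494.

\bibitem[Col05]{CT05} J.-L. Colliot-Th\'el\`ene, \emph{Un th\'eor\`eme de finitude pour le groupe de Chow des z\'ero-cycles d'un groupe alg\'ebrique lin\'eaire sur un corps $p$-adique}, Invent. Math. 159 (2005), 589--606.

\bibitem[dJHS11]{dJHS} A. J. de Jong, X. He and J. Starr, \emph{Families of rationally simply connected varieties over surfaces and torsors for semisimple groups}, Publ. Math. IH\'ES 114 (2011), 1--85.

\bibitem[dJS03]{dJS} A. J. de Jong and J. Starr, \emph{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. 125 (2003), 567--580.

\bibitem[DGX26]{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

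\bibitem[FJ08]{FJ} M. Fried and M. Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem[FL81]{FL} W. Fulton and R. Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981, 26--92.

\bibitem[GHS03]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem[HT06]{HT06} B. Hassett and Y. Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. 163 (2006), 171--190.

\bibitem[Hu10]{Hu} Y. Hu, \emph{Weak approximation over function fields of curves over large or finite fields}, Math. Ann. 348 (2010), 357--377.

\bibitem[Jou83]{Jou} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

\bibitem[KA79]{AK} S. Kleiman and A. Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979), 775--790.

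\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol99]{Kol99} J. Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. 150 (1999), 357--367.

\bibitem[Kol03]{Kol03} J. Koll\'ar, \emph{Rationally connected varieties and fundamental groups}, in Higher dimensional varieties and rational points, Springer, 2003, 69--92.

\bibitem[Kol04]{Kol04} J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. 40 (2004), 689--708.

\bibitem[KS03]{KS} J. Koll\'ar and E. Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J. 120 (2003), 251--267.

\bibitem[KT25]{KT} J. Koll\'ar and Z. Tian, \emph{Stable maps of curves and algebraic equivalence of 1-cycles}, Duke Math. J. 174 (2025).

\bibitem[Liu26]{Liu} Liu, \emph{Proof of the Hassett--Tschinkel weak approximation conjecture}, preprint, October 2026, as reported in \cite{Wu}.

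\bibitem[Pop96]{Pop} F. Pop, \emph{Embedding problems over large fields}, Ann. of Math. 144 (1996), 1--34.

\bibitem[RS09]{RS} M. Roth and J. Starr, \emph{A local-global principle for weak approximation on varieties over function fields}, arXiv:0908.0096.

\bibitem[TX26]{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem[Wit12]{Wit} O. Wittenberg, \emph{Z\'ero-cycles sur les fibrations au-dessus d'une courbe de genre quelconque}, Duke Math. J. 161 (2012), 2113--2166.

\bibitem[Wu26]{Wu} P. Wu, \emph{Approximation of sections over real curves}, arXiv:2611.41331.

\end{thebibliography}

\end{document}
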